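# A short proof of the uniform bound for linear equations in a multiplicative group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Evertse, Schlickewei and Schmidt showed that in characteristic $0$ the equation $a_1x_1+\cdots+a_nx_n=1$ has at most $\exp((6n)^{3n}(r+1))$ nondegenerate solutions in a group of rank $r$. We give a direct proof, with the bound $\exp(2^{10n}(r+1))$. It uses neither the Subspace Theorem nor lower bounds for heights on subvarieties of tori. Apart from elementary facts, it needs only the classical Roth lemma and the absolute Siegel lemma.

## 1. Introduction

Fix a field $K$ of characteristic $0$, elements $a_1,\dots,a_n\in K^*$, and a subgroup $\Gamma$ of $(K^*)^n$ whose rank $r=\dim_{\mathbb Q}\Gamma\otimes\mathbb Q$ is finite. Our subject is the equation

$$a_1x_1+\cdots+a_nx_n=1,\qquad (x_1,\dots,x_n)\in\Gamma. \tag{1.1}$$

A solution is *nondegenerate* if every nonempty subsum of the left-hand side is different from $0$.

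**Theorem 1.1.** *Equation (1.1) has at most*

$$A(n,r)=\exp\left(2^{10n}(r+1)\right)$$

*nondegenerate solutions.*

For $n=1$ there is at most one solution, and for $n\ge2$ we have $2^{10}<(6n)^3$. So Theorem 1.1 contains the main theorem of Evertse, Schlickewei and Schmidt [8], whose bound is $\exp((6n)^{3n}(r+1))$.

The proof in [8] rests on two deep theorems. Solutions of large height are handled by the absolute quantitative Subspace Theorem of Evertse and Schlickewei [7]. That theorem depends in turn on the work of Roy and Thunder [15] and on a sharp Roth lemma [4] derived from Faltings' Product Theorem. Solutions of small height are handled by Schmidt's theorem on small points of subvarieties of tori [17].

Later work strengthened both inputs. Evertse and Ferretti [6] improved the first. Amoroso and Viada [1] improved the second and reached the bound $(8n)^{4n^4(n+r+1)}$, which is much better than ours. Another route to uniform bounds combines a Vojta inequality with a theorem on small points; see Rémond [13] and, for semiabelian varieties, Han, Luo and Yu [11]. All proofs known to us use two inputs of this depth. Our aim is to do without them, and three observations make this possible.

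1. To a solution $\mathbf x$ we attach the hyperplane with coefficient vector $\mathbf x$. Its successive minima have a gap. Unless the subspace below the gap gives rise to a number of large height, it is stable under a nonscalar diagonal matrix, and then a subsum of $\mathbf x$ vanishes (Section 6). This short argument replaces the exceptional subspace and the reduction to the semistable case, which occupy Sections 15–18 of [6].

2. One extra linear condition on the auxiliary polynomial, together with Gaussian elimination, replaces Davenport's lemma and the height estimates that go with it (Section 7). We look at a single coefficient of the polynomial, so no derivatives have to be estimated and no grid of points is needed. Roth's lemma suffices in its classical form.

3. A congruence and one Wronskian dispose of the small solutions (Section 9).

Much of the framework is inherited. Specialization, the division of solutions by direction and size, and the induction on $n$ follow [8]. Exterior powers and the reduction of Roth's lemma for linear forms to the usual one are due to Schmidt [16]. The auxiliary polynomial is of the kind used by Faltings and Wüstholz [9] and in [6]. The triangular basis in Section 7 is an algebraic remnant of Davenport's lemma and of Evertse's substitute for it [5]. The link between exceptional subspaces and subsums appears in [6, Lemma 15.3], and diagonal multipliers are used for a different problem in [12, §5.2]. The congruence and the determinant in Section 9 come from Bombieri and Zannier [3] and Schmidt [17], and the Wronskian argument adapts one of Reznick [14].

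## 2. Algebraic points

Let $n\ge2$. Vectors are multiplied and divided coordinatewise. Put

$$X=\{\mathbf x\in\overline{\mathbb Q}^{\,n+1}: x_0+\cdots+x_n=0\},\qquad G=\{1\}\times(\overline{\mathbb Q}^{\,*})^n .$$

From Section 5 onward, a *solution* is a point of $X\cap G$ for which no nonempty proper subsum of $x_0+\cdots+x_n$ vanishes.

**Theorem 2.1.** *Let $S$ be a finite set of such points, contained in a subgroup of $G$ of rank at most $r+1$, where $r\ge0$. Then $S$ is covered by at most $\exp(2^{10n-1}(r+1))$ proper linear subspaces of $X$.*

We use the absolute values $|\cdot|_v$ of a number field $F$ with the usual absolute normalization. The product formula holds, and

$$|b_1+\cdots+b_t|_v\le t^{\kappa_v}\max_i|b_i|_v,$$

where $\kappa_v=0$ at the finite places and $\sum_v\kappa_v=1$. For a nonzero vector $\mathbf z$ put

$$|\mathbf z|_v=\max_j|z_j|_v,\qquad h(\mathbf z)=\sum_v\log|\mathbf z|_v,$$

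and for a number $\theta$ put $h(\theta)=h(1,\theta)$. These heights are nonnegative and independent of $F$. Moreover $h(\mathbf y\mathbf z)\le h(\mathbf y)+h(\mathbf z)$ when $\mathbf y\mathbf z\ne\mathbf 0$. For $\mathbf x\ne\mathbf 0$ write

$$E(\mathbf x)=\{\mathbf z\in\overline{\mathbb Q}^{\,n+1}:x_0z_0+\cdots+x_nz_n=0\}.$$

We quote two general lemmas.

**Lemma 2.2** (absolute Siegel lemma). *The space $E(\mathbf x)$ has a basis $\mathbf g_1,\dots,\mathbf g_n$ with $\sum_a h(\mathbf g_a)\le h(\mathbf x)+n^2$.*

Indeed, let $H$ be the multiplicative height formed with Euclidean norms at the infinite places. By [15, Theorem 2.2], for any $c>2^{n(n-1)/2}$ an $n$-dimensional space $E$ has a basis with $\prod_a H(\mathbf g_a)\le cH(E)$. In our case $H(E)=H(\mathbf x)\le\sqrt{n+1}\,e^{h(\mathbf x)}$.

**Lemma 2.3** (Roth's lemma [2, Lemma 6.3.7]). *Let $d_1,\dots,d_m$ be positive integers. Let $Q\in\mathbb Z[Y_1,\dots,Y_m]$ be nonzero, of degree at most $d_i$ in $Y_i$, with coefficients of absolute value at most $C$. Suppose that $\theta_1,\dots,\theta_m\in\overline{\mathbb Q}$ and $0<\sigma\le1/2$ satisfy*

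$$d_{i+1}\le\sigma d_i\quad(i<m),\qquad d_ih(\theta_i)\ge\sigma^{-1}(\log C+4md_1)\quad(i\le m).$$

*Then the Taylor expansion of $Q$ at $(\theta_1,\dots,\theta_m)$ contains a monomial $\prod_i(Y_i-\theta_i)^{b_i}$ with $\sum_i b_i/d_i\le2m\sigma^{1/2^{m-1}}$.*

We also need two textbook facts.

- *Siegel's lemma* [2, Lemma 2.9.1]. A system of at most $M/2$ homogeneous linear equations in $M$ unknowns, with integer coefficients bounded by $C\ge1$, has a nonzero integer solution bounded by $MC$.
- *Bézout's inequality* [10, Example 8.3.1]. The number of irreducible components of an intersection of projective hypersurfaces is at most the product of their degrees.

## 3. Specialization

It is enough to bound the size of an arbitrary finite set $\mathcal M$ of nondegenerate solutions of (1.1). Enlarge $K$ so that it contains $\overline{\mathbb Q}$. Consider the $a_j$, the coordinates of the points of $\mathcal M$, their nonempty subsums in (1.1), and the nonzero differences of their coordinates. These elements and their inverses generate a $\overline{\mathbb Q}$-algebra $R$ of finite type.

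The Nullstellensatz provides a homomorphism $R\to\overline{\mathbb Q}$, which sends units to nonzero numbers. It therefore maps $\mathcal M$ injectively to a set of nondegenerate solutions of an equation (1.1) over $\overline{\mathbb Q}$. The new solutions lie in a homomorphic image of the group generated by $\mathcal M$, and this image has rank at most $r$. So we may assume $K=\overline{\mathbb Q}$.

## 4. Deduction of Theorem 1.1 from Theorem 2.1

We use induction on $n$, for all groups of rank at most $r$. Let $n\ge2$ and let $\mathcal M$ be as above. Theorem 2.1 applies to the points $(1,-a_1x_1,\dots,-a_nx_n)$ with $(x_1,\dots,x_n)\in\mathcal M$. The last $n$ coordinates form a coordinate system on $X$. Hence $\mathcal M$ is covered by at most $\exp(2^{10n-1}(r+1))$ hyperplanes $b_1x_1+\cdots+b_nx_n=0$.

Fix one of them. For each point of $\mathcal M$ on it, choose a minimal nonempty set $J\subset\{i:b_i\ne0\}$ with $\sum_{i\in J}b_ix_i=0$. Then $|J|\ge2$. Fix $J$, and fix distinct $j,k\in J$. The tuple $(x_i/x_k)_{i\in J\setminus\{k\}}$ is a nondegenerate solution of an equation in $|J|-1<n$ unknowns, and it lies in a homomorphic image of $\Gamma$. Thus $x_j/x_k$ takes at most $A(n-1,r)$ values.

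Given such a value $c$, substitute $x_j=cx_k$ in (1.1). By nondegeneracy, the new coefficient $a_k+ca_j$ is nonzero and $(x_i)_{i\ne j}$ is a nondegenerate solution of the new equation. This leaves at most $A(n-1,r)$ possibilities. Altogether

$$|\mathcal M|\le\exp\left(2^{10n-1}(r+1)\right)\cdot2^n\cdot A(n-1,r)^2\le A(n,r).\qquad\square$$

The remaining sections prove Theorem 2.1.

## 5. Heights in multiplicative groups

For $\mathbf x\in G$ with coordinates in $F$, put $\operatorname{Log}\mathbf x=(\log|x_j|_v)_{j,v}$. We measure such arrays by the sum $\|\cdot\|$ of the absolute values of their entries. This norm does not change when $F$ is enlarged. Since $x_0=1$ and $\sum_v\bigl|\log|x_j|_v\bigr|=2h(x_j)$, we have

$$h(\mathbf x)\le\|\operatorname{Log}\mathbf x\|\le2n\,h(\mathbf x). \tag{5.1}$$

When $h(\mathbf x)>0$, the *direction* of $\mathbf x$ is $\xi(\mathbf x)=\operatorname{Log}\mathbf x/h(\mathbf x)$. Thus $\|\xi(\mathbf x)\|\le2n$.

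As $\operatorname{Log}$ is a homomorphism, $\operatorname{Log}S$ spans a real space of dimension at most $r+1$. In that space, a set of vectors of norm at most $R$ can be split into at most

$$(1+4R/\rho)^{r+1} \tag{5.2}$$

parts of diameter at most $\rho$. To see this, take a maximal $\rho/2$-separated subset and compare the volumes of the balls of radius $\rho/4$ about its points with that of a ball of radius $R+\rho/4$.

## 6. Properties of large solutions

Call a solution $\mathbf x$ *large* if $h(\mathbf x)\ge4n^3$, and *small* otherwise. The next lemma is the only place in the proof of Theorem 2.1 where the condition on subsums is used.

**Lemma 6.1.** *Let $\mathbf x$ be a large solution, of height $h$. There are a basis $\mathbf g_1,\dots,\mathbf g_n$ of $E(\mathbf x)$, with heights $\lambda_1\le\cdots\le\lambda_n$, and an index $k$ with $1\le k<n$, having the following properties.*

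(a) *$\lambda_1+\cdots+\lambda_n\le h+n^2$ and $\lambda_{k+1}-\lambda_k\ge h/n^2$.*

(b) *Every nonzero $\mathbf z\in E(\mathbf x)$ with $h(\mathbf z)\le\lambda_k+h/n^2$ lies in $U=\langle\mathbf g_1,\dots,\mathbf g_k\rangle$.*

(c) *The matrix $(x_jg_{aj})_{1\le a\le k,\,1\le j\le n}$ has two nonzero $k\times k$ minors whose quotient has height at least $h/n^3$.*

*Proof.* By Lemma 2.2 we can choose a basis for which $\sum\lambda_a$ is at most $h+n^2$ and exceeds its infimum over all bases by less than $1$. A vector $\mathbf z\in E(\mathbf x)$ outside $\langle\mathbf g_1,\dots,\mathbf g_a\rangle$ can be exchanged for some $\mathbf g_b$ with $b>a$. Hence

$$h(\mathbf z)>\lambda_{a+1}-1. \tag{6.1}$$

The vector $\mathbf 1=(1,\dots,1)$ lies in $E(\mathbf x)$ and has height $0$, so the case $a=0$ gives $\lambda_1<1$.

Up to signs and a common factor, the maximal minors of the basis are $x_0,\dots,x_n$. Therefore

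$$h\le\sum_a\lambda_a+\log n!\le n\lambda_n+\tfrac12n(n-1).$$

So for some $k$,

$$\lambda_{k+1}-\lambda_k\ge\frac{\lambda_n-\lambda_1}{n-1}\ge\frac h{n(n-1)}-\frac32\ge\frac h{n^2}+1,$$

where we used $h\ge4n^3$. This gives (a), and with (6.1) it gives (b).

The vectors $\mathbf x\mathbf g_a$ are independent and lie in $X$, so the matrix in (c) has rank $k<n$. By Cramer's rule there is a nonzero vector $\mathbf t=(0,t_1,\dots,t_n)$, whose nonzero entries are $k\times k$ minors up to sign, such that $\sum_jt_jx_jz_j=0$ for all $\mathbf z\in U$. This says that $\mathbf tU\subset E(\mathbf x)$.

Suppose that $h(\mathbf t)\le h/n^2$. Applying (b) to $\mathbf t\mathbf g_1,\dots,\mathbf t\mathbf g_k$, we get $\mathbf tU\subset U$. Also $\mathbf 1\in U$ by (b). Hence

$$(f(t_0),\dots,f(t_n))\in U\subset E(\mathbf x)$$

for every polynomial $f$. Choose $f$ with $f(0)=1$ and vanishing at all the nonzero $t_j$. Then $\sum_{j:\,t_j=0}x_j=0$. This subsum is nonempty and proper, which is impossible.

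Thus $h(\mathbf t)>h/n^2$. Fix $b$ with $t_b\ne0$. Since $h(\mathbf t)\le\sum_{j=1}^nh(t_j/t_b)$, assertion (c) follows. $\square$

For each large solution we fix such data, and write $k(\mathbf x)$ and $U(\mathbf x)$ for the index and the subspace.

## 7. Large solutions with widely spaced heights

Put

$$\varepsilon=2^{1-4n},\qquad m=2^{10n-2},\qquad\sigma=(\varepsilon/2)^{2^{m-1}},\qquad\Omega=\sigma^{-2}.$$

Using $n\le2^{n-1}$, one checks that

$$8n^32^{n-1}\varepsilon\le1,\qquad\varepsilon^2m\ge4n^2,\qquad16n^3m\sigma\le1,\qquad16n^2/\Omega\le\varepsilon. \tag{7.1}$$

**Proposition 7.1.** *There are no large solutions $\mathbf x_1,\dots,\mathbf x_m$, with a common value $k=k(\mathbf x_i)$, whose heights $h_i$ and directions satisfy*

$$h_1\ge\Omega,\qquad h_{i+1}\ge\Omega h_i\quad(i<m),\qquad\|\xi(\mathbf x_i)-\xi(\mathbf x_1)\|\le\varepsilon\quad(i\le m).$$

Suppose there are. Let $\mathbf g_{ib}$ and $\lambda_{ib}$ be the data of Lemma 6.1 for $\mathbf x_i$, and let $F$ contain the coordinates of all these vectors. We shall construct a polynomial $P$ and estimate the weight of one of its monomials in two ways.

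**Coordinates.** Let

$$l=n-k,\qquad W=\textstyle\bigwedge^lX,\qquad N=\dim W=\binom nl\le2^{n-1}.$$

Denote by $p_J$ the Plücker coordinates on $W$, where $J\subset\{0,\dots,n\}$ and $|J|=l$. For each $j$, those with $j\notin J$ form a coordinate system, which we call *system $j$*. By the equation of $X$, every $p_J$ is a combination of the coordinates of any one system with coefficients $0,\pm1$.

We work on $W^m$. In the $i$th factor, take the basis

$$\bigwedge_{b\in I}\mathbf x_i\mathbf g_{ib}\qquad(I\subset\{1,\dots,n\},\ |I|=l),$$

and give the vector with index $I$ the weight $\sum_{b\in I}\lambda_{ib}/h_i$. List these vectors as $\mathbf u_{i1},\dots,\mathbf u_{iN}$ so that their weights satisfy $\mu_{i1}\le\cdots\le\mu_{iN}$. The last one has $I=\{k+1,\dots,n\}$. Lemma 6.1(a) gives

$$0\le\mu_{ia}\le2,\qquad\mu_{iN}-\mu_{i,N-1}\ge\frac1{n^2},\qquad\frac1N\sum_a\mu_{ia}\le\frac ln+\varepsilon. \tag{7.2}$$

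Put $\nu_{ia}=\mu_{ia}$ for $a<N$, and $\nu_{iN}=\mu_{iN}-1/n^2$. These weights also lie in $[0,2]$ and are nondecreasing in $a$.

Let $t_{i1},\dots,t_{iN}$ be the coordinates dual to the $\mathbf u_{ia}$. The form $t_{iN}$ is proportional to

$$\mathbf w\longmapsto\mathbf x_i\mathbf g_{i1}\wedge\cdots\wedge\mathbf x_i\mathbf g_{ik}\wedge\mathbf w .$$

So, up to signs and a common factor, its coefficients in system $0$ are the minors in Lemma 6.1(c).

Gaussian elimination yields a basis $\mathbf u'_{ia}\in\mathbf u_{ia}+\langle\mathbf u_{ib}:b<a\rangle$ and a numbering $y_{i1},\dots,y_{iN}$ of the coordinates of system $0$ such that $y_{ib}(\mathbf u'_{ia})=0$ for $b<a$. (At step $a$, clear the coordinates already chosen, and take for $y_{ia}$ a coordinate that is nonzero on the resulting vector.) The coordinates $t'_{ia}$ dual to this basis satisfy

$$t_{ia}\in\langle t'_{ib}:b\ge a\rangle,\qquad y_{ia}\in\langle t'_{ib}:b\le a\rangle,\qquad t'_{iN}=t_{iN}. \tag{7.3}$$

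**The auxiliary polynomial.** Put $T=h_m/\varepsilon$, $d_i=\lceil T/h_i\rceil$ and $D=\sum_id_i$. Then

$$T\le d_ih_i\le(1+\varepsilon)T,\qquad d_{i+1}\le\sigma d_i,\qquad D\le2d_1\le4T/\Omega. \tag{7.4}$$

We consider polynomials on $W^m$ that are homogeneous of degree $d_i$ in the $i$th factor. In any coordinates, their monomials are indexed by the arrays $\alpha=(\alpha_{ia})$ of nonnegative integers with $\sum_a\alpha_{ia}=d_i$. The number $M$ of such arrays is at most $N^D$. By a *monomial of $P$* we mean one with nonzero coefficient.

For weights $w_{ia}\in[0,2]$ write

$$w(\alpha)=\sum_{i,a}w_{ia}\frac{\alpha_{ia}}{d_i},\qquad\overline w=\frac1N\sum_{i,a}w_{ia}.$$

If $\alpha$ is chosen uniformly at random, $w(\alpha)$ is a sum of $m$ independent variables with values in $[0,2]$. Its mean is $\overline w$ by symmetry, and its variance is at most $m$. By Chebyshev's inequality and (7.1), at most $M/(4n^2)$ arrays have $|w(\alpha)-\overline w|>\varepsilon m$.

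We impose the following conditions on $P$.

(i) For all distinct $j,s\in\{0,\dots,n\}$, each monomial of $P$ in system $j$, with exponents $\alpha_{iJ}$, satisfies

$$\Bigl|\sum_ie_{is}-\frac{ml}n\Bigr|\le\varepsilon m,\qquad\text{where } e_{is}=\sum_{J\ni s}\frac{\alpha_{iJ}}{d_i}\in[0,1].$$

(ii) Each monomial $y^\alpha$ of $P$ satisfies $\nu(\alpha)\le\overline\nu+\varepsilon m$.

Condition (i) corresponds to the weights $w_{iJ}=1$ for $s\in J$ and $w_{iJ}=0$ otherwise, for which $\overline w=ml/n$. So (i) and (ii) require at most $(n^2+n+1)M/(4n^2)\le M/2$ coefficients to vanish. These are linear equations for the $M$ coefficients of $P$ in system $0$, with integer coefficients bounded by $N^D$.

Siegel's lemma gives $P\ne0$ satisfying (i) and (ii), whose coefficients in system $0$ are integers bounded by $N^{2D}$. In every system, the coefficients of $P$ are then integers whose absolute values have sum at most $N^{4D}$.

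**Lemma 7.2.** *Every monomial $t^\beta$ of $P$ satisfies $\mu(\beta)\ge m\bigl(l/n-(4n+4)\varepsilon\bigr)$.*

*Proof.* Let $c\in F^*$ be the coefficient of $t^\beta$, and write $\xi=\xi(\mathbf x_1)$. At each place $v$ choose $j=j(v)\in\{0,\dots,n\}$ with $\xi_{jv}$ maximal. The product formula and the definition of the height give

$$\sum_v\sum_{s\ne j(v)}\xi_{sv}=-\sum_v\max_s\xi_{sv}=-1. \tag{7.5}$$

If $\mathbf u_{ia}$ has index $I$, put $\gamma_{iav}=\sum_{b\in I}\log|\mathbf g_{ib}|_v$. Then $\sum_v\gamma_{iav}=h_i\mu_{ia}$, and expansion of the determinant gives

$$\log|p_J(\mathbf u_{ia})|_v\le\kappa_v\log n!+\gamma_{iav}+\sum_{s\in J}\log|x_{is}|_v .$$

Write $P$ in system $j(v)$ and substitute $p_J=\sum_ap_J(\mathbf u_{ia})t_{ia}$ in the $i$th factor. Each monomial produces at most $N^D$ terms, so

$$\log|c|_v\le\kappa_vD\log(N^5n!)+\sum_{i,a}\beta_{ia}\gamma_{iav}+\max_\alpha\sum_i\sum_{s\ne j(v)}e_{is}\,d_i\log|x_{is}|_v . \tag{7.6}$$

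Here $\alpha$ runs through the monomials of $P$ in that system.

Write $d_i\operatorname{Log}\mathbf x_i=T\xi+\eta_i$. Then

$$\eta_i=(d_ih_i-T)\,\xi(\mathbf x_i)+T\,(\xi(\mathbf x_i)-\xi),$$

so $\|\eta_i\|\le(2n+1)\varepsilon T$. By (i), the maximum in (7.6) is at most

$$Tm\frac ln\sum_{s\ne j(v)}\xi_{sv}+\varepsilon Tm\sum_s|\xi_{sv}|+\sum_{i,s}|\eta_{isv}| .$$

Now sum (7.6) over $v$. From (7.5) and $\|\xi\|\le2n$ we obtain

$$0\le D\log(N^5n!)+\sum_{i,a}\beta_{ia}h_i\mu_{ia}-Tm\frac ln+(4n+1)\varepsilon Tm .$$

By (7.1) and (7.4), the first term is at most $4n^2D\le\varepsilon T$. By (7.2) and (7.4), the second is at most $T\mu(\beta)+2\varepsilon Tm$. The lemma follows. $\square$

**Lemma 7.3.** *Some monomial $t'^{\,\beta}$ of $P$ satisfies $\sum_i\beta_{iN}/d_i\le\varepsilon m$.*

*Proof.* By Lemma 6.1(c), in each factor there are two coordinates $Y_i,Y_i'$ of system $0$ such that $t_{iN}$ is proportional to

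$$L_i=Y_i-\theta_iY'_i+(\text{a linear form in }Z),\qquad h(\theta_i)\ge h_i/n^3 .$$

Here $Z$ stands for all the remaining coordinates of system $0$, in all factors.

Write $P=\sum_\delta R_\delta(L,Y')Z^\delta$, and choose $\delta$ of least total degree with $R_\delta\ne0$. By minimality, when $P$ is written in system $0$ the coefficient of $Z^\delta$ is $R_\delta(Y-\theta Y',Y')$. Hence

$$Q(Y)=R_\delta(Y_1-\theta_1,\dots,Y_m-\theta_m,1,\dots,1)$$

has integer coefficients bounded by $N^{2D}$, and has degree at most $d_i$ in $Y_i$. It is nonzero because $R_\delta$ is homogeneous in each pair $(L_i,Y_i')$. By (7.1) and (7.4),

$$\sigma^{-1}(2D\log N+4md_1)\le8(n+m)\sigma T\le T/n^3\le d_ih(\theta_i).$$

So Lemma 2.3 applies, and its bound $2m\sigma^{1/2^{m-1}}$ equals $\varepsilon m$. Thus $R_\delta$ has a monomial whose exponents $b_i$ in the $L_i$ satisfy $\sum b_i/d_i\le\varepsilon m$.

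It follows that $P$ is not in the ideal generated by the products $\prod_iL_i^{b_i}$ with $\sum b_i/d_i>\varepsilon m$. Since $t'_{iN}$ is proportional to $L_i$, this is the assertion. $\square$

*Proof of Proposition 7.1.* Take $\beta$ from Lemma 7.3. By (7.3), expressing the $t_{ia}$ in terms of the $t'_{ib}$ cannot lower the $\mu$-weight of a monomial. So Lemma 7.2 gives

$$\mu(\beta)\ge m\Bigl(\frac ln-(4n+4)\varepsilon\Bigr).$$

Likewise, expressing the $y_{ia}$ in terms of the $t'_{ib}$ cannot raise the $\nu$-weight. So (ii) gives $\nu(\beta)\le\overline\nu+\varepsilon m$. Since $\overline\nu=\overline\mu-m/(n^2N)$, we deduce from (7.2) that

$$\mu(\beta)=\nu(\beta)+\frac1{n^2}\sum_i\frac{\beta_{iN}}{d_i}\le m\Bigl(\frac ln-\frac1{n^2N}+3\varepsilon\Bigr).$$

The two estimates imply $1\le(4n+7)n^2N\varepsilon<8n^32^{n-1}\varepsilon$, contrary to (7.1). $\square$

## 8. Covering the large solutions

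**Corollary 8.1.** *The large solutions in $S$ are covered by at most $e^{m(r+1)}$ proper subspaces of $X$.*

*Proof.* By (5.2), they fall into at most $n(1+8n/\varepsilon)^{r+1}$ classes such that, within a class, $k(\mathbf x)$ is constant and any two directions are at distance at most $\varepsilon$.

In a given class, pick a point of least height $h_1\ge\Omega$, then a point of least height $h_2\ge\Omega h_1$, and so on. By Proposition 7.1 this stops after fewer than $m$ steps. So the heights in the class lie in at most $m$ intervals of the form $[H,\Omega H)$, one of which is $[1,\Omega)$. Cover each of these by at most $3\varepsilon^{-1}\log\Omega$ intervals of the form $[H,(1+\varepsilon)H)$.

Consider the points of one class with heights in one such short interval. Let $\mathbf x$ be one of least height and let $\mathbf y$ be any of them. Then $\mathbf y/\mathbf x\in E(\mathbf x)$, and by (5.1)

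$$h(\mathbf y/\mathbf x)\le\|h(\mathbf y)\xi(\mathbf y)-h(\mathbf x)\xi(\mathbf x)\|\le(2n+1)\varepsilon h(\mathbf x)\le h(\mathbf x)/n^2 .$$

By Lemma 6.1(b), $\mathbf y$ lies in the proper subspace $\mathbf xU(\mathbf x)$ of $X$.

Finally, $\log\Omega<3n2^m$, and both $9n^2/\varepsilon$ and $1+8n/\varepsilon$ are at most $m$. So the number of subspaces is at most

$$n(1+8n/\varepsilon)^{r+1}\cdot m\cdot9n2^m/\varepsilon\le m^{r+3}2^m\le e^{m(r+1)}.\qquad\square$$

## 9. Small solutions

**Proposition 9.1.** *Let $\mathcal Z$ be a subset of $G$ that lies in a proper linear subspace of $\overline{\mathbb Q}^{\,n+1}$. Suppose its points have height at most $\rho=2^{-2n^4}$. Then $\mathcal Z$ is covered by at most $2^{n^6}$ hyperplanes of the form $z_j=cz_k$ with $j\ne k$.*

*Proof.* Put $\tau=n(n+1)/2$, so that $\tau+1\le n^2$ and $(n+1)!\le2^\tau$. Choose a prime $p$ with $2^{\tau+1}<p<2^{\tau+2}$. Let $q$ be one of $1,p,\dots,p^\tau$. Then $q\le2^{\tau(\tau+2)}<2^{n^4}$.

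We first show that the points $\mathbf z^q$ with $\mathbf z\in\mathcal Z$ lie in a hyperplane. Take $\mathbf z_0,\dots,\mathbf z_n\in\mathcal Z$ and put $\Delta=\det(z_{ij}^q)$. The polynomial $\det(Z_{ij}^q)-\det(Z_{ij})^q$ is homogeneous of degree $q$ in each row, and its coefficients are divisible by $p$. Since $\det(z_{ij})=0$, we get

$$|\Delta|_v\le|p|_v\prod_i|\mathbf z_i|_v^q\quad(v\text{ finite}),\qquad|\Delta|_v\le(n+1)!^{\kappa_v}\prod_i|\mathbf z_i|_v^q\quad(v\text{ infinite}).$$

If $\Delta\ne0$, the product formula yields $p\le(n+1)!\,e^{(n+1)q\rho}<2(n+1)!$, which is false. So $\Delta=0$, as required.

Thus for each of the $\tau+1$ values of $q$ there is a nontrivial relation

$$b_{q0}z_0^q+\cdots+b_{qn}z_n^q=0\qquad(\mathbf z\in\mathcal Z). \tag{9.1}$$

By Bézout's inequality, these equations define a subset of $\mathbb P^n$ with at most $2^{n^6}$ irreducible components. Let $V$ be a component that meets $\mathcal Z$. Setting $z_0=1$, we regard the $z_j$ as nonzero elements of the function field $\overline{\mathbb Q}(V)$. It remains to show that some quotient $z_j/z_k$ with $j\ne k$ is constant.

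Suppose not. In characteristic $0$, the derivations of $\overline{\mathbb Q}(V)$ over $\overline{\mathbb Q}$ that kill a given nonconstant function form a proper subspace. So some derivation $\partial$ kills none of these quotients. This means that the functions $w_j=\partial z_j/z_j$ are distinct.

By induction on $a$, we have $\partial^a(z_j^q)=z_j^qf_{aj}(q)$, where $f_{aj}$ is a polynomial over $\overline{\mathbb Q}(V)$, independent of $q$, of the form

$$f_{aj}(q)=w_j^aq^a+\text{terms of lower degree}.$$

Hence $\det(f_{aj})_{0\le a,j\le n}$ has degree exactly $\tau$, its leading coefficient being the Vandermonde determinant of the $w_j$. But differentiating (9.1) shows that it vanishes at $\tau+1$ values of $q$. This is a contradiction. $\square$

**Corollary 9.2.** *The small solutions in $S$ are covered by at most $e^{m(r+1)}$ proper subspaces of $X$.*

*Proof.* They satisfy $\|\operatorname{Log}\mathbf x\|\le8n^4$. By (5.2), they fall into at most

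$$(1+32n^4/\rho)^{r+1}\le2^{3n^4(r+1)}$$

classes whose images under $\operatorname{Log}$ have diameter at most $\rho$.

Fix $\mathbf x$ in a class. As $\mathbf y$ runs through the class, the points $\mathbf y/\mathbf x$ lie in $E(\mathbf x)$ and have height at most $\rho$. By Proposition 9.1, the class is covered by at most $2^{n^6}$ hyperplanes $y_j=c'y_k$. None of these contains $X$, because $n\ge2$. The total number of subspaces is at most $2^{n^6+3n^4(r+1)}\le e^{m(r+1)}$. $\square$

## 10. Proof of Theorem 2.1

By Corollaries 8.1 and 9.2, the set $S$ is covered by at most

$$2e^{m(r+1)}\le e^{2m(r+1)}=\exp\left(2^{10n-1}(r+1)\right)$$

proper subspaces of $X$. This proves Theorem 2.1, and with it Theorem 1.1. $\square$
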